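\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Jac}{Jac}

\title[Hyperbolicity and Pointwise Transversality]{Hyperbolicity and Pointwise Transversality in Polynomial Diffeomorphisms of ${\mathbb C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A polynomial diffeomorphism of $\C^2$ with positive entropy is conjugate, by the work of Friedland and Milnor \cite{FM}, to a composition of generalized H\'enon mappings. We call such a composition $f$ a \emph{H\'enon map}. Its Jacobian determinant is a constant $b\ne0$, and $f$ is \emph{conservative} if $|b|=1$.

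We write $K^\pm$ for the sets of points with bounded forward/backward orbit, and we put $K:=K^+\cap K^-$, $J^\pm:=\partial K^\pm$ and $J:=J^+\cap J^-$. The closure of the set of saddle periodic points is a subset $J^*$ of $J$. The map is \emph{hyperbolic} if $J$ is a hyperbolic set. In this case $J=J^*$, and the stable and unstable manifolds of the points of $J$ are transverse complex curves lying in $K^+$ and $K^-$ (see \cite{BS1}). Dujardin \cite{D} proved that $f$ is hyperbolic as soon as $J^*$ is a hyperbolic set.

It is natural to ask how much of this picture is needed in order to recover hyperbolicity. Bedford and Smillie \cite[Theorem 8.3]{BS8} showed that it is enough for $J^+$ and $J^-$ to carry transverse Riemann surface laminations near $J$. Transversality of the laminations was later shown to be automatic, by Bedford and Dujardin \cite{BD} and by Bedford, Guerini and Smillie \cite{BGS}. The criteria of \cite{BD} are phrased in terms of a uniform lower bound on the size of the local invariant manifolds of saddles.

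Another approach passes through \emph{quasi-hyperbolicity}, which asks that the normalized parametrizations of the stable and unstable manifolds of saddles form normal families \cite{BS8}. For such maps, \cite[Theorem 1]{BGS} provides a stable and an unstable manifold through every point of $J^*$. The main result of that paper, \cite[Theorem 2]{BGS}, says that a quasi-hyperbolic map is hyperbolic if and only if these manifolds are nowhere tangent. It extends a theorem of \cite{BSr} on real maps of maximal entropy.

Each of these results starts from a uniformity assumption: a lamination, a bound on size, or a normal family. We show here that no such assumption is needed. By a \emph{disk through $x$} we mean a holomorphic map $\phi$ from the unit disk $\D$ to $\C^2$ with $\phi(0)=x$ and $\phi'(0)\neq0$. Two disks through $x$ are \emph{transverse} if their derivatives at $0$ are linearly independent.

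\begin{mainthm}\label{thm:1}
A H\'enon map $f$ is hyperbolic if and only if through every $x\in J$ there pass a disk in $K^+$ and a disk in $K^-$ which are transverse. If $|b|\ne1$, it suffices to have such disks through every $x\in J^*$.
\end{mainthm}

The disks may be arbitrarily small. They are not assumed to be invariant, to be mutually disjoint, to depend measurably on $x$, or to shrink under iteration.

When the disks do shrink we can say more. The stable and unstable sets of $x$ are
$$\mathbb W^{s/u}_x:=\{y\in\C^2:\ |f^n(y)-f^n(x)|\to0\ \text{ as }n\to\pm\infty\}.$$
A \emph{stable/unstable disk} at $x$ is a disk through $x$ with image in $\mathbb W^{s/u}_x$. We call $x$ a \emph{point of tangency} if it has a stable disk and an unstable disk which are not transverse.

\begin{mainthm}\label{thm:2}
Let $f$ be a H\'enon map such that every point of $J^*$ has a stable disk and an unstable disk. Then $f$ is hyperbolic if and only if $J^*$ contains no point of tangency. If $f$ is not hyperbolic, there is a point of tangency $c\in J^*$ whose limit sets $\alpha(c)$ and $\omega(c)$ are both hyperbolic sets.
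\end{mainthm}

Quasi-hyperbolic maps satisfy the hypothesis, so Theorem \ref{thm:2} contains \cite[Theorem 2]{BGS}. Its last assertion also sharpens the conclusion: one only has to look for tangencies between the classical stable and unstable manifolds of hyperbolic sets (Corollary \ref{cor:classical}). One case is left open by the two theorems. We do not know whether $J$ may be replaced by $J^*$ when $|b|=1$ and the disks are only assumed to lie in $K^\pm$.

The proofs begin with a linear criterion for hyperbolicity which goes back to Sacker and Sell \cite{SS}, Selgrade \cite{Se} and Ma\~n\'e \cite{M}. In the presence of transverse disks, it shows that hyperbolicity can fail only if some disk in $K$, centered in $J$, is neither expanded nor contracted. For $|b|\ne1$ such a disk is normally attracting or repelling, and it is ruled out in \S\ref{sec:neutral}. The conservative case is the main difficulty. There we use recurrence to produce two crossing families of disks in $K$, and we show that they force a point of $J$ into the interior of $K$. This requires a version of the cross theorem of several complex variables for irregular families of curves, given in \S\ref{sec:cross}. Theorems \ref{thm:1} and \ref{thm:2} are proved in \S\ref{sec:char}. In \S\ref{sec:cons} we add a criterion for dissipative maps which involves $K^-$ alone.

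\section{Bounded covectors}\label{sec:cov}

We use the following known facts.
\begin{itemize}
\item[(F1)] The set $K$ is compact. The iterates $f^{\pm n}$, $n\ge0$, are uniformly bounded on each bounded subset of $K^\pm$. There are continuous plurisubharmonic functions $G^\pm\ge0$ with $K^\pm=\{G^\pm=0\}$. See \cite{BS1}.
\item[(F2)] If $|b|=1$, then $K^\pm\setminus K$ has zero volume \cite{FM}. Hence $\Int K^\pm=\Int K$ and $J=K\setminus\Int K$.
\item[(F3)] If $J^*$ is a hyperbolic set, then $J=J^*$, so $f$ is hyperbolic \cite{D}.
\end{itemize}
Hyperbolic sets are always compact, invariant and of saddle type.

For a point $x$, a vector $v$ at $x$ and a covector $\xi$ at $x$, we write
$$x_n=f^n(x),\qquad v_n=D_xf^n(v),\qquad \xi_n=\xi\circ(D_xf^n)^{-1}\qquad(n\in\Z).$$
We say that $\xi$ is \emph{bounded} if $\sup_{n\in\Z}|\xi_n|<\infty$. Since $\xi(v)=\xi_n(v_n)$, we have
\begin{equation}\label{eq:pair}
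\xi\text{ bounded and }\xi(v)\ne0\quad\Longrightarrow\quad\inf_{n\in\Z}|v_n|>0.
\end{equation}
The next statement is an instance of the results of \cite{SS,Se}, and the use of covectors to express transversality comes from \cite{M}. We include a proof of the form that we need.

\begin{proposition}\label{prop:linear}
A compact invariant set $\Lambda\subset J$ is hyperbolic if and only if there is no nonzero bounded covector at any point of $\Lambda$.
\end{proposition}

\begin{proof}
If $\Lambda$ is hyperbolic, a bounded covector vanishes on $E^s$ and $E^u$ by \eqref{eq:pair}, so it is zero.

Suppose conversely that there is no nonzero bounded covector. Then there is $N$ such that $\max_{|j|\le N}|\xi_j|\ge2|\xi|$ for all covectors $\xi$ over $\Lambda$. Indeed, otherwise a limit of unit covectors violating this inequality, with $N\to\infty$, would be bounded. Put $\theta=2^{-1/N}$. Given $\xi\neq0$ and $0<k<n$, we can move the index $k$ by steps of length at most $N$, at least doubling the norm at each step, until it leaves the interval $(0,n)$. This takes at least $k/N$ steps if it leaves on the left, and at least $(n-k)/N$ steps if it leaves on the right. So there is a constant $C\ge1$ with
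\begin{equation}\label{eq:convex}
|\xi_k|\le C\max\{\theta^k|\xi_0|,\ \theta^{n-k}|\xi_n|\},\qquad 0\le k\le n.
\end{equation}

We claim that each $x\in\Lambda$ has a unit covector with bounded forward orbit. Suppose not. By compactness of the unit sphere there is $m$ such that each unit covector $\xi$ at $x$ satisfies $|\xi_k|>C$ for some $0\le k\le m$. We may assume that $C\theta^m<1$. By \eqref{eq:convex} we have $|\xi_n|\ge1$ for all $n\ge m$. Applying \eqref{eq:convex} again, we find $|\xi_k|\le C\theta^l|\xi_{k+l}|$ for $k\ge m$ and $l\ge0$. Since $\xi$ is arbitrary, this says that $\|D_{x_k}f^l\|\le C\theta^l$. Fix $l$ with $C\theta^l\le1/4$. For small $\varepsilon>0$, the map $f^l$ sends $B(x_k,\varepsilon)$ into $B(x_{k+l},\varepsilon)$ for all $k\ge m$. Thus $x_m\in\Int K^+$, which is impossible since $x_m\in J$.

Letting $n\to\infty$ in \eqref{eq:convex}, and arguing in the same way with $f^{-1}$, we obtain unit covectors $\xi^+,\xi^-$ at each $x\in\Lambda$ with
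\begin{equation}\label{eq:decay}
|\xi^+_n|\le C\theta^n,\qquad|\xi^-_{-n}|\le C\theta^n\qquad(n\ge0).
\end{equation}
The forward orbit of $\xi^-$ must be unbounded. Hence $\xi^+$ and $\xi^-$ are independent, and $\C\xi^+$ is exactly the set of covectors with bounded forward orbit. The same holds for $\C\xi^-$ in backward time. So the lines $E^s_x=\ker\xi^+$ and $E^u_x=\ker\xi^-$ are well defined, transverse and invariant. They are continuous in $x$ because \eqref{eq:decay} is a closed condition. In particular there is $\gamma>0$ with $|\xi^+(v)|\ge\gamma|v|$ for all $x\in\Lambda$ and $v\in E^u_x$, and then
$$|v_n|\ge|\xi^+(v)|/|\xi^+_n|\ge\gamma C^{-1}\theta^{-n}|v|\qquad(n\ge0).$$
Likewise $E^s$ is uniformly expanded by $f^{-1}$.
\end{proof}

\section{Neutral disks}\label{sec:neutral}

Let $\cD^\pm$ be the set of holomorphic maps $\phi:\D\to K^\pm$ with $\phi(0)\in K$ and $|\phi-\phi(0)|\le1$. Let $\cH$ be the set of all holomorphic maps $\D\to K$. These spaces are compact for locally uniform convergence, and $\chi\mapsto f\circ\chi$ is a homeomorphism of $\cH$. A disk in $K^\pm$ through a point of $K$ belongs to $\cD^\pm$ after we replace $\phi(\zeta)$ by $\phi(\varepsilon\zeta)$, and we always assume that this has been done.

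By (F1) there is $R$ such that $|f^{\pm n}\circ\phi|\le R$ for all $\phi\in\cD^\pm$ and $n\ge0$. The Cauchy estimates give
\begin{equation}\label{eq:cauchy}
|(f^{\pm n}\circ\phi)'(0)|\le R,\qquad\phi\in\cD^\pm,\ n\ge0.
\end{equation}
If $\phi\in\cD^+$ is a stable disk at $x$, then $f^n\circ\phi-x_n$ is uniformly bounded and tends to $0$ pointwise, hence locally uniformly. With the same remark for $f^{-1}$, we have
\begin{equation}\label{eq:shrink}
\lim_{n\to\pm\infty}|v_n|=0\quad\text{if $v$ is tangent to a stable/unstable disk at }x\in K.
\end{equation}

\begin{definition}
A map $\chi\in\cH$ is a \emph{neutral disk} if $\inf_{n\in\Z}|(f^n\circ\chi)'(0)|>0$.
\end{definition}

For $\phi\in\cD^\pm$ we let $\Omega^\pm(\phi)$ be the set of limits of subsequences of $(f^{\pm n}\circ\phi)_{n\ge0}$.

\begin{lemma}\label{lem:limit}
The set $\Omega^\pm(\phi)$ is a nonempty compact invariant subset of $\cH$. If $\inf_{n\ge0}|(f^{\pm n}\circ\phi)'(0)|>0$, then it consists of neutral disks.
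\end{lemma}

\begin{proof}
It is nonempty and compact by Montel's theorem. If $\chi=\lim f^{\pm n_j}\circ\phi$, then $f^k\circ\chi=\lim f^{k\pm n_j}\circ\phi$ for every $k\in\Z$. This proves invariance. It also shows that $|f^k\circ\chi|\le R$ for all $k$, so $\chi(\D)\subset K$, and that a lower bound on the derivatives passes to every $f^k\circ\chi$.
\end{proof}

\begin{proposition}\label{prop:neutral}
If $|b|\ne1$, there is no neutral disk $\chi$ with $\chi(0)\in J$.
\end{proposition}

\begin{proof}
We may assume that $|b|<1$. Let $\chi$ be neutral and put $\chi_n=f^n\circ\chi$. Choose a unit vector $u_n$ orthogonal to $\chi_n'(0)$, and set $H_n(z,w)=\chi_n(z)+wu_n$. These maps are uniformly bounded on $\D^2$, and their Jacobians at the origin are bounded away from $0$. So there are $r,\varepsilon,C>0$, independent of $n$, with the following properties. On the bidisk of radius $3r$ the map $H_n$ is injective and $C^{-1}\le|\Jac H_n|\le C$, and the image of this bidisk contains the $\varepsilon$-neighborhood of $\chi_n(\{|z|\le2r\})$.

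Fix $k$ with $C^2|b|^k\le1/4$. The maps $g_n=H_{n+k}^{-1}\circ f^k\circ H_n$ are defined and uniformly bounded on a fixed bidisk $\{|z|<2r,\ |w|<r'\}$, and they fix each point $(z,0)$. Thus $Dg_n(z,0)$ is triangular, with diagonal entries $1$ and $\Jac g_n(z,0)$. The latter has modulus at most $1/4$. By the Cauchy estimates there are $r'',C'>0$, independent of $n$, such that $(\tilde z,\tilde w)=g_n(z,w)$ satisfies
$$|\tilde w|\le|w|/2,\qquad|\tilde z-z|\le C'|w|\qquad\text{for }|z|\le r,\ |w|\le r''.$$
If $|z|<r/2$ and $|w|<\min\{r'',r/(4C')\}$, the successive images of $(z,w)$ under $g_0,g_k,g_{2k},\dots$ therefore stay in this region. So $H_0(z,w)\in K^+$, and $\chi(0)\in\Int K^+$.
\end{proof}

Together with Lemma \ref{lem:limit}, this gives the following.

\begin{corollary}\label{cor:liminf}
Suppose that $|b|\ne1$. If $v$ is the tangent vector of a disk in $K^\pm$ through a point of $J$, then $\inf_{n\ge0}|v_{\pm n}|=0$.
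\end{corollary}

\section{Crossing families of graphs}\label{sec:cross}

There is no dynamics in this section. By the cross theorem (see \cite{Si}), if $E,E'\subset\D$ are nontrivial continua containing $0$, an analytic curve in $\D^2$ which avoids $(E\times\D)\cup(\D\times E')$ cannot come close to the origin. We need to replace the vertical and horizontal disks by graphs which may intersect each other and need not vary continuously. The intersections are controlled by a minimum modulus estimate of Cartan type.

For a holomorphic function $h$ on $\D$ with $h(0)\ne0$, put
$$e_r(h):=\log^+\frac{|h(0)|}{\min_{|w|=r}|h(w)|}.$$

\begin{lemma}\label{lem:cartan}
There is $r_0\in(0,1/4)$ such that whenever $|h|\le1$ on $\D$ and $h(0)\ne0$,
$$\frac1{r_0}\int_{r_0}^{2r_0}e_r(h)\,dr\le\frac18\log\frac1{|h(0)|}.$$
\end{lemma}

\begin{proof}
We have $\log(1/|h|)=H+\sum_aB_a$, where $H\ge0$ is harmonic, $a$ runs over the zeros of $h$ with multiplicity, and $B_a(w)=\log|(1-\bar aw)/(w-a)|$. It suffices to show, for each summand $U$, that the average of $(\max_{|w|=r}U-U(0))^+$ over $r\in[r_0,2r_0]$ is at most $U(0)/8$.

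If $U=H$, or if $U=B_a$ with $|a|\ge\sqrt{r_0}$, then $U$ is nonnegative and harmonic for $|w|<\sqrt{r_0}$. Harnack's inequality gives $U(w)\le U(0)(1+2\sqrt{r_0})/(1-2\sqrt{r_0})$ for $|w|\le2r_0$. This is enough when $r_0$ is small.

If $|a|<\sqrt{r_0}$, we use
$$\max_{|w|=r}B_a-B_a(0)\le\log\frac{2|a|}{\bigl|r-|a|\bigr|}.$$
For $|a|\ge4r_0$ the right side is at most $\log4$. For $|a|<4r_0$ it is at most the positive function $\log(8r_0/|r-|a||)$, whose average is at most $1+\log16$. In both cases the average of the positive part is less than $4$. On the other hand $B_a(0)\ge\frac12\log(1/r_0)\ge32$ when $r_0$ is small.
\end{proof}

\begin{proposition}\label{prop:cross}
Let $Q$ be a relatively closed subset of $\D^2$. Suppose that for every $s\in(0,1/4)$ there are holomorphic functions $g_s,h_s$ on $\D$ with
$$|g_s(0)|=|h_s(0)|=s,\qquad|g_s'|\le1/4,\qquad|h_s'|\le1/4,$$
whose graphs $\{z=g_s(w)\}$ and $\{w=h_s(z)\}$ lie in $Q$. Then some neighborhood of the origin is disjoint from every closed analytic curve $V\subset\D^2$ with $V\cap Q=\emptyset$.
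\end{proposition}

\begin{proof}
We will construct a pluriharmonic function on $\D^2\setminus Q$ which is smaller near the origin than on the boundary of a suitable bidisk.

The functions $g$ with $|g(0)|\le1/4$, $|g'|\le1/4$ and graph in $Q$ form a compact metrizable space. The continuous map $g\mapsto|g(0)|$ thus has a Borel section over its image. So we may assume that $g_s$, and likewise $h_s$, is a Borel function of $s$. Note that $|g_s-g_t|\le1$ and $|g_s(0)-g_t(0)|\ge|s-t|$.

Let $r_0$ be as in Lemma \ref{lem:cartan}, let $0<\rho<r_0/4$, and put $A=\log(1/\rho)$. Let $m$ be the normalized Lebesgue measure on $(0,\rho)$. For each $s\in(0,\rho)$,
\begin{equation}\label{eq:energy}
\int\log\frac{\rho}{|s-t|}\,dm(t)\le2,
\end{equation}
and the integrand is nonnegative. By Lemma \ref{lem:cartan}, \eqref{eq:energy} and Fubini's theorem, there is $r_1\in[r_0,2r_0]$ with
$$\iint e_{r_1}(g_s-g_t)\,dm(s)\,dm(t)\le\frac{A+2}8.$$
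Hence the set $S$ of those $s$ for which $\int e_{r_1}(g_s-g_t)\,dm(t)\le(A+2)/4$ has $m(S)\ge1/2$. Let $m_1\le2m$ be the normalized restriction of $m$ to $S$. For $|w|=r_1$ and $s\neq t$ we have
$$\log\frac1{|g_s(w)-g_t(w)|}\le A+\log\frac\rho{|s-t|}+e_{r_1}(g_s-g_t).$$
Integrating in $t$ gives
\begin{equation}\label{eq:pot}
\int\log\frac1{|g_s(w)-g_t(w)|}\,dm_1(t)\le\frac32A+5,\qquad s\in S,\ |w|=r_1.
\end{equation}

Now define
$$u_1(z,w):=\int\log|z-g_t(w)|\,dm_1(t).$$
Near a point of $\D^2\setminus Q$ the integrands are uniformly bounded and pluriharmonic, so $u_1$ is pluriharmonic on $\D^2\setminus Q$. Let $(z,w)\notin Q$ with $|w|=r_1$. The number $\inf_{t\in S}|z-g_t(w)|$ is positive, and we choose $s\in S$ for which $|z-g_s(w)|$ is at most twice this number. Then $|g_s(w)-g_t(w)|\le3|z-g_t(w)|$ for all $t\in S$, and \eqref{eq:pot} gives
$$u_1(z,w)\ge-\tfrac32A-5-\log3.$$
Exchanging the two coordinates, we obtain a radius $r_2\in[r_0,2r_0]$ and a function $u_2(z,w)=\int\log|w-h_t(z)|\,dm_2(t)$ which satisfies the same bound on $\{|z|=r_2\}\setminus Q$.

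Let $B=\{|z|\le r_2,\ |w|\le r_1\}$. On the face $|w|=r_1$ of $B$ we have $|w-h_t(z)|\ge r_0-\rho-r_0/2\ge r_0/4$ for all $t<\rho$, so $u_2\ge\log(r_0/4)$. The same holds for $u_1$ on the other face. Therefore
$$u_1+u_2\ge-\tfrac32A-5+\log(r_0/12)\qquad\text{on }\partial B\setminus Q.$$
If $|z|,|w|<\rho$, then $|z-g_t(w)|$ and $|w-h_t(z)|$ are less than $3\rho$, so
$$u_1+u_2\le-2A+2\log3\qquad\text{for }|z|,|w|<\rho.$$
We fix $\rho$ so small that the second bound is less than the first. If $V$ is as in the statement, the minimum of $u_1+u_2$ on $V\cap B$ is attained on $V\cap\partial B$. So $V$ does not meet $\{|z|,|w|<\rho\}$.
\end{proof}

\section{Characterization of hyperbolicity}\label{sec:char}

If $f$ is hyperbolic, its local stable and unstable manifolds provide the disks required in Theorem \ref{thm:1}. For the converse we distinguish two cases according to the value of $|b|$.

\subsection{Proof of Theorem \ref{thm:1} in the non-conservative case}
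Suppose that $|b|\ne1$ and that there are transverse disks in $K^+$ and $K^-$ through every point of $J^*$. By Corollary \ref{cor:liminf} and \eqref{eq:pair}, a bounded covector at $x\in J^*$ vanishes on the tangent vectors of both disks, so it is zero. By Proposition \ref{prop:linear} the set $J^*$ is hyperbolic, and by (F3) so is $f$.\qed

\subsection{Proof of Theorem \ref{thm:1} in the conservative case}
Suppose that $|b|=1$, that there are transverse disks in $K^+$ and $K^-$ through every point of $J$, and that $f$ is not hyperbolic. We will find a point of $J$ in the interior of $K$.

Recall that every nonempty compact invariant set of a homeomorphism contains a minimal set, and that a continuous equivariant map takes minimal sets onto minimal sets. We call $\chi\in\cH$ \emph{minimal} if it belongs to a minimal set for the action of $f$ on $\cH$. Put
$$Z_0:=\{\chi(0):\ \chi\in\cH\text{ is minimal},\ \chi'(0)\ne0\}\cap J,\qquad Z:=\overline{Z_0}.$$
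Precomposition with an automorphism of $\D$ commutes with the action of $f$, so it preserves minimality. Thus
\begin{equation}\label{eq:recenter}
\chi\text{ minimal},\quad\chi'(\zeta)\ne0,\quad\chi(\zeta)\in J\quad\Longrightarrow\quad\chi(\zeta)\in Z_0.
\end{equation}

\begin{lemma}
The set $Z_0$ is not empty.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:linear} there is a nonzero bounded covector $\xi$ at some $x\in J$. By transversality, one of the two disks $\phi\in\cD^\pm$ through $x$ has $\xi(\phi'(0))\ne0$. By \eqref{eq:pair} and Lemma \ref{lem:limit}, the compact invariant set $\Omega^\pm(\phi)$ consists of neutral disks. Their centers lie in $J$, and some of them are minimal.
\end{proof}

At a point of $Z_0$, a disk in $K^+$ or $K^-$ can be exchanged for a disk in $K$ with the same tangent vector.

\begin{lemma}\label{lem:jet}
Let $x\in Z_0$, and let $\phi\in\cD^\pm$ satisfy $\phi(0)=x$. Then there is a minimal $\chi\in\cH$ with $\chi(0)=x$ and $\chi'(0)=\phi'(0)$.
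\end{lemma}

\begin{proof}
By the definition of $Z_0$, the orbit closure $Y$ of $x$ is a minimal set, and there is a vector $v\ne0$ at $x$ which is tangent to a disk in $K$. The full orbit of $v$ is bounded. One of the two transverse disks through $x$ has tangent vector independent of $v$. So by \eqref{eq:cauchy} the matrices $D_xf^n$ are bounded either for $n\ge0$ or for $n\le0$.

Consider the homeomorphism $(y,M)\mapsto(f(y),D_yf\cdot M)$ of $Y\times GL_2(\C)$. Since $|\det D_xf^n|=1$, one of the two half-orbits of $(x,\mathrm{Id})$ is relatively compact. Its limit set contains a minimal set $X$. This set projects onto $Y$, so it contains a point $(x,M_0)$. Put $u=M_0^{-1}\phi'(0)$. The map $(y,M)\mapsto(y,Mu)$ takes $X$ onto a minimal set $T$ for the action of $Df$ on tangent vectors, and $T$ contains $(x,\phi'(0))$.

The map $\chi\mapsto(\chi(0),\chi'(0))$ is continuous and equivariant, and it sends $\Omega^\pm(\phi)$ into $T$. It therefore sends any minimal subset of $\Omega^\pm(\phi)$ onto $T$. A preimage of $(x,\phi'(0))$ in such a subset is the required $\chi$.
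\end{proof}

Next we obtain some uniformity from Baire's theorem. For a basis $a=(a^+,a^-)$ of $\C^2$, let $\|\cdot\|_a$ be the maximum norm in this basis. Let $F_a$ be the set of $x\in Z$ for which there are $\phi^\pm\in\cD^\pm$ with
$$\phi^\pm(0)=x,\qquad\|(\phi^\pm)'(0)-a^\pm\|_a\le1/100.$$
Each $F_a$ is closed, because $\cD^\pm$ is compact. By hypothesis the sets $F_a$ cover $Z$ as $a$ runs through a countable dense set of bases. So one of them contains a nonempty relatively open subset $O$ of $Z$, and we fix this $a$. By Lemma \ref{lem:jet}, for every $x\in O\cap Z_0$ there are minimal $\chi_x^\pm\in\cH$ with
\begin{equation}\label{eq:crosses}
\chi_x^\pm(0)=x,\qquad\|(\chi_x^\pm)'(0)-a^\pm\|_a\le1/100.
\end{equation}

Fix $p\in O\cap Z_0$. For small $\delta>0$ the map
$$\Phi(z,w):=\chi^+_p(\delta z)+\chi^-_p(\delta w)-p$$
is a biholomorphism from the bidisk of radius $4$ onto a neighborhood of $p$ whose intersection with $Z$ lies in $O$. It maps both coordinate axes into $K$. Put $Q=\D^2\cap\Phi^{-1}(K)$.

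\begin{lemma}\label{lem:graphs}
If $\delta$ is small enough, $Q$ satisfies the hypothesis of Proposition \ref{prop:cross}.
\end{lemma}

\begin{proof}
Let $0<s<1/4$. We claim that there is $z_s$ with $|z_s|=s$ and $\Phi(z_s,0)\in J$. If not, then by (F2) the circle $\Phi(\{|z|=s\}\times\{0\})$ lies in $\Int K$. So $G^++G^-$ vanishes on $\Phi(\{|z|=s\}\times\{w\})$ for all small $w$. By the maximum principle it vanishes on the disks bounded by these circles. Then $p\in\Int K$, which is false.

The point $x=\Phi(z_s,0)=\chi_p^+(\delta z_s)$ belongs to $Z_0$ by \eqref{eq:recenter}, and hence to $O$. So the disk $\chi_x^-$ is defined. By \eqref{eq:crosses}, the coordinates of $(\chi^-_x)'(0)$ in the basis $((\chi^+_p)'(0),(\chi^-_p)'(0))$ are within $1/40$ of $(0,1)$. The second derivatives of the elements of $\cH$ are uniformly bounded near $0$. It follows that for $\delta$ small, independently of $s$, the curve
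$$\zeta\mapsto(z(\zeta),w(\zeta)):=\Phi^{-1}(\chi^-_x(\delta\zeta))$$
is defined for $|\zeta|<2$ and satisfies $|z'|\le1/10$ and $|w'-1|\le1/10$. It starts at $(z_s,0)$. Thus $w$ is univalent and its image contains $\D$. The function $g_s=z\circ w^{-1}$ on $\D$ has $g_s(0)=z_s$ and $|g_s'|\le1/9$, and its graph lies in $Q$. The functions $h_s$ are obtained by exchanging the two axes.
\end{proof}

Since $p\in J$, there are points $y\notin K$ arbitrarily close to $p$. The orbit of such a point is unbounded, while $K$ is bounded and invariant. So some coordinate $P$ of some iterate $f^n$, $n\in\Z$, satisfies $|P(y)|>\max_K|P|$. The algebraic curve $\{P=P(y)\}$ contains $y$ and is disjoint from $K$. Pulling these curves back by $\Phi$, we obtain closed analytic curves in $\D^2$ which avoid $Q$ and come arbitrarily close to the origin. This contradicts Lemma \ref{lem:graphs} and Proposition \ref{prop:cross}, and Theorem \ref{thm:1} is proved.\qed

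\subsection{Proof of Theorem \ref{thm:2}}
By \eqref{eq:shrink}, a point of tangency carries a vector $v\ne0$ with $v_n\to0$ as $|n|\to\infty$. There is no such vector over a hyperbolic set. So it remains to prove the last assertion of the theorem. Suppose that $f$ is not hyperbolic. The statement is symmetric in $f$ and $f^{-1}$, so we may assume that $|b|\le1$.

Let $\mathcal B$ be the set of points of $J^*$ which carry a covector $\xi$ with $|\xi|\ge1/2$ and $\sup_{n\in\Z}|\xi_n|\le1$. This set is compact. Any nonzero bounded covector can be brought to this form by iterating and rescaling. So by Proposition \ref{prop:linear}, a compact invariant subset of $J^*$ is hyperbolic exactly when it is disjoint from $\mathcal B$. By (F3), $\mathcal B$ is not empty. Zorn's lemma gives a compact invariant set $\Lambda\subset J^*$ which meets $\mathcal B$ and is minimal with this property. All proper compact invariant subsets of $\Lambda$ are hyperbolic.

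Let $c\in\Lambda\cap\mathcal B$. By \eqref{eq:pair} and \eqref{eq:shrink}, a nonzero bounded covector at $c$ vanishes on the tangent vectors of the stable and unstable disks. Thus $c$ is a point of tangency. Let $v$ be a unit vector tangent to both disks, so that $v_n\to0$ as $|n|\to\infty$. We will show that $c$ belongs to neither $\omega(c)$ nor $\alpha(c)$. These are then proper subsets of $\Lambda$, and hence hyperbolic.

Suppose that $c\in\omega(c)$. The sets
$$\{\phi(0):\ \phi\in\cD^-,\ |\phi'(0)|\ge1/j\},\qquad j\ge1,$$
are closed and cover $\omega(c)$. By Baire's theorem one of them contains a nonempty relatively open subset of $\omega(c)$. The orbit of $c$ lies in $\omega(c)$, so it visits this subset at arbitrarily large times $n$. At such a time there is $\phi\in\cD^-$ with $\phi(0)=c_n$ and $|\phi'(0)|\ge1/j$. The backward orbit of $\phi'(0)$ is bounded, that of $v_n$ tends to $0$, and $|\det Df^{-1}|\ge1$. So these two vectors are proportional. Now \eqref{eq:cauchy} gives $|v|/|v_n|\le jR$, which contradicts $v_n\to0$.

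Hence $\omega(c)$ is hyperbolic. An expanding cone field on $\omega(c)$ extends to a neighborhood of this set, so some vector at $c$ has unbounded forward orbit. It follows that for every $n$, the vectors at $c_{-n}$ with bounded forward orbit are exactly the multiples of $v_{-n}$.

Suppose now that $c\in\alpha(c)$. The same application of Baire's theorem gives an integer $j$ and arbitrarily large $n$ for which there is $\phi\in\cD^+$ with $\phi(0)=c_{-n}$ and $|\phi'(0)|\ge1/j$. By the previous paragraph $\phi'(0)$ is a multiple of $v_{-n}$. So \eqref{eq:cauchy} gives $|v|/|v_{-n}|\le jR$, which contradicts $v_{-n}\to0$.\qed

\section{Consequences}\label{sec:cons}

We first restate Theorem \ref{thm:2} in terms of the stable and unstable manifolds $W^{s/u}_x$ of the uniform theory.

\begin{corollary}\label{cor:classical}
Suppose that every point of $J^*$ has a stable and an unstable disk, as is the case if $f$ is quasi-hyperbolic. If $f$ is not hyperbolic, then there are a hyperbolic set $\Lambda$ and points $x,y\in\Lambda$ such that $W^s_x$ and $W^u_y$ have a tangency.
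\end{corollary}

\begin{proof}
Let $c$ be as in Theorem \ref{thm:2}. The set $\alpha(c)\cup\omega(c)$ is hyperbolic by Proposition \ref{prop:linear}. So is the set $\Lambda$ of points whose orbits stay in a small closed neighborhood of it. For large $n$, form a pseudo-orbit from the past of a point of $\omega(c)$ close to $c_n$ and the future of $c_n$. By the shadowing lemma \cite[Theorem 18.1.2]{KH}, it is closely followed by the orbit of a point of $\Lambda$, and $c_n$ lies in the local stable manifold of that point. Thus $c\in W^s_x$ for some $x\in\Lambda$, and similarly $c\in W^u_y$ for some $y\in\Lambda$. The common tangent vector of the two disks at $c$ tends to $0$ in both directions of time, so it is tangent to both manifolds.
\end{proof}

For dissipative maps, Bedford and Dujardin \cite{BD} gave criteria for hyperbolicity which involve only the unstable manifolds, assumed to have uniform geometry. We finish with a pointwise criterion of this kind. If $|b|<1$, two independent vectors at the same point cannot both have bounded backward orbit. So if $x\in K$ lies on a disk in $K^-$, the tangent line $E_x$ of this disk is the set of all vectors at $x$ with bounded backward orbit. In particular it does not depend on the disk, and it is invariant.

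\begin{theorem}
Suppose that $|b|<1$ and that through every $x\in J^*$ there passes a disk in $K^-$. The following are equivalent:
\begin{itemize}
\item[(i)] $f$ is hyperbolic.
\item[(ii)] The line $E_x$ depends continuously on $x\in J^*$.
\item[(iii)] $\sup_{n\ge0}|b|^{-n}\|D_xf^n|_{E_x}\|=\infty$ for every $x\in J^*$.
\end{itemize}
\end{theorem}

\begin{proof}
If (i) holds, then $E=E^u$, which gives (ii).

Assume (ii). By Corollary \ref{cor:liminf}, for each $x\in J^*$ there is $n\ge1$ with $\|D_xf^{-n}|_{E_x}\|<1/2$. This is an open condition on $x$, so by compactness $n$ may be taken bounded. Hence $E$ is uniformly contracted by $f^{-1}$ and uniformly expanded by $f$. This gives (iii).

Assume (iii), and suppose that $\xi$ is a nonzero bounded covector at $x\in J^*$. By Corollary \ref{cor:liminf} and \eqref{eq:pair} it vanishes on $E_x$, so $\xi=\det(v,\cdot)$ for some nonzero $v\in E_x$. Then $\xi_n=b^{-n}\det(v_n,\cdot)$, and $|\xi_n|=|b|^{-n}|v_n|$ is unbounded, a contradiction. Now (i) follows from Proposition \ref{prop:linear} and (F3).
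\end{proof}

\begin{thebibliography}{BGS}

\bibitem[BD]{BD} E. Bedford and R. Dujardin, \emph{Topological and geometric hyperbolicity criteria for polynomial automorphisms of $\C^2$}, Ergodic Theory Dynam. Systems 42 (2022); arXiv:2006.02088.

\bibitem[BGS]{BGS} E. Bedford, L. Guerini and J. Smillie, \emph{Hyperbolicity and quasi-hyperbolicity in polynomial diffeomorphisms of $\C^2$}, arXiv:1601.06268.

\bibitem[BS1]{BS1} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem[BS8]{BS8} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VIII: Quasi-expansion}, Amer. J. Math. 124 (2002), 221--271.

\bibitem[BSr]{BSr} E. Bedford and J. Smillie, \emph{Real polynomial diffeomorphisms with maximal entropy: tangencies}, Ann. of Math. 160 (2004), 1--26.

\bibitem[D]{D} R. Dujardin, \emph{Saddle hyperbolicity implies hyperbolicity for polynomial automorphisms of $\C^2$}, Math. Res. Lett. 27 (2020); arXiv:1806.10917.

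\bibitem[FM]{FM} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem[M]{M} R. Ma\~n\'e, \emph{Characterizations of AS diffeomorphisms}, in Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977, 389--394.

\bibitem[SS]{SS} R. Sacker and G. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations 15 (1974), 429--458.

\bibitem[Se]{Se} J. Selgrade, \emph{Isolated invariant sets for flows on vector bundles}, Trans. Amer. Math. Soc. 203 (1975), 359--390.

\bibitem[Si]{Si} J. Siciak, \emph{Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\C^n$}, Ann. Polon. Math. 22 (1969), 145--171.

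\end{thebibliography}

\end{document}
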